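\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\renewcommand{\SS}{\mathbb S}
\newcommand{\lL}{\mathcal L}
\newcommand{\conSum}{\mathbin{\#}}
\newcommand{\defin}[1]{\textbf{#1}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Subcritical surgery can create fillings]{Subcritical contact
  surgery can create symplectic fillings}
\author{Claude}
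\date{Autonomous unpublished manuscript}

\begin{abstract}
  In dimension three, Eliashberg proved that a subcritical contact
  surgery can be undone inside any symplectic filling.  Ghiggini,
  Niederkr\"uger and Wendl asked whether this remains true for
  symplectically aspherical fillings in higher dimensions.  We show
  that from dimension seven on, not even the existence of a filling
  survives.  Every closed connected contact manifold, the standard
  sphere included, results from a single surgery of index three on a
  contact manifold that has no semipositive strong filling.  In
  particular, the round ball is a counterexample to the question.
  Surgery of index two can create Stein fillings in the same way.  The
  obstruction is the Alexander polynomial of a classical knot, which
  appears in the twisted Floer homology of two Lagrangian disks.
\end{abstract}

\maketitle

\section{Introduction}

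\subsection{The main result and corollaries}

Attaching a Weinstein handle of index $k$ to a $2n$-dimensional
symplectic filling changes its boundary by a \defin{contact surgery of
  index $k$} \cite{Wei}.  The surgery is \defin{subcritical} if $k<n$.
Subcritical handles are governed by an $h$-principle \cite{CE}, and one
expects them to have no bearing on symplectic rigidity.  For $n=2$ this
expectation is a theorem of Eliashberg \cite{Eli,CE}: a filling of the
surgered manifold always consists of a filling of the original manifold
and a handle.  Thus subcritical surgery never turns a non-fillable
contact $3$-manifold into a fillable one.  Ghiggini, Niederkr\"uger and
Wendl raised the corresponding problem in higher dimensions.

\begin{question}[{\cite[Question~1.1]{GNW}}]\label{q:main}
  Let $(M',\xi')$ be the result of a subcritical contact surgery on a
  closed contact manifold $(M,\xi)$.  Does each (symplectically
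  aspherical) filling of $M'$ come from a filling of $M$ by attaching
  the handle?
\end{question}

They proved that the belt sphere of the surgery is nullhomologous in
every semipositive filling of $M'$.  For aspherical fillings they showed
that it is null-bordant, and that it is nullhomotopic if $n=3$ or
$(n,k)=(4,3)$.  Further positive evidence comes from the
Eliashberg--Floer--McDuff theorem \cite{McD} and its extensions by
Barth--Geiges--Zehmisch \cite{BGZ} and Zhou \cite{Zho}.  For instance,
the aspherical fillings of a simply connected, subcritically Stein
fillable contact manifold are all diffeomorphic.  On the negative side,
the analogue of Question~\ref{q:main} for almost contact manifolds fails
\cite{BCS}, and a blow-up construction in \cite{GNW} shows that
asphericity cannot be dropped.  In the latter example, however, both $M$
and $M'$ are Stein fillable.  These results leave open the most basic
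part of the question, namely whether $M$ has to be fillable when $M'$
is.  We show that it does not.

All contact structures will be co-oriented.  A compact symplectic
manifold $(W^{2n},\omega)$ is a \defin{strong filling} of $(M,\xi)$ if
$\p W=M$ as oriented manifolds and $\omega$ has a primitive near $M$
that restricts to a contact form for $\xi$.  For the more general
\defin{weak fillings} we refer to \cite{MNW}.  A filling is
\defin{symplectically aspherical} if $\omega$ vanishes on $\pi_2(W)$.
It is \defin{semipositive} if no class in $\pi_2(W)$ has $\omega>0$ and
$3-n\le c_1<0$.  Stein fillings and Liouville fillings are aspherical,
and aspherical fillings are semipositive.

\begin{theorem}\label{thm:main}
  Let $(N,\xi_N)$ be any closed connected contact manifold of dimension
  $2n-1\ge7$.  Then $M=N\conSum(\SS^2\times\SS^{2n-3})$ carries a
  contact structure $\xi$ with the following properties.
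  \begin{itemize}
  \item[(a)] A single contact surgery of index $3$ on $(M,\xi)$
    produces $(N,\xi_N)$.
  \item[(b)] $(M,\xi)$ has no semipositive strong filling.
  \end{itemize}
\end{theorem}

The surgery is subcritical because $n\ge4$.  The theorem answers
Question~\ref{q:main} negatively for the simplest filling there is.

\begin{corollary}\label{cor:sphere}
  For $n\ge4$, the standard contact sphere $\SS^{2n-1}$ is obtained by
  one subcritical surgery from a contact structure on
  $\SS^2\times\SS^{2n-3}$ that has no symplectically aspherical weak
  filling.
\end{corollary}

In fact, restricting attention to a special class of aspherical strong
fillings, such as flexible or subcritical Stein domains, cannot rescue
the question.

\begin{corollary}\label{cor:all}
  Every closed connected contact manifold $N$ of dimension at least
  seven can be written as a subcritical surgery on a contact manifold
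  $M$ in such a way that no semipositive strong filling of $N$ is
  obtained by attaching the handle to a weak filling of $M$.
\end{corollary}

There is a parallel result for index two.  Let $N_1$ be the contact
connected sum of $N$ with the standard $\SS^2\times\SS^{2n-3}$, the
boundary of a ball with one Weinstein $2$-handle and $c_1=0$.  If $N$ is
the standard sphere, then $N_1$ is subcritically Stein fillable.

\begin{theorem}\label{thm:two}
  For $N$ as in Theorem~\ref{thm:main}, the contact manifold $N_1$ is
  obtained by a single contact surgery of index $2$ from a contact
  structure on $N_1\conSum(\SS^1\times\SS^{2n-2})$ that has no
  semipositive strong filling.
\end{theorem}

\begin{remark}
  The homotopy class of the belt sphere, which is the obstruction
  studied in \cite{GNW}, does not detect these examples, since in
  Corollary~\ref{cor:sphere} the filling is contractible.  Note also
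  that the case $(n,k)=(4,3)$ is included.
\end{remark}

\begin{remark}
  Our method needs a surgery that kills an element of $\pi_2$, and it
  uses that isotropic surfaces are subcritical.  It therefore says
  nothing about connected sums, about indices $k\ge4$, or about
  dimension five.  Semipositivity serves only to control sphere
  bubbling, both in our argument and in the theorem of \cite{GNW} that
  we quote.
\end{remark}

\subsection{Idea of the proof}

We obtain $M$ by contact $(+1)$-surgery on a two-component Legendrian
link in an auxiliary manifold $Y$.  A filling of $M$ then gives a filling
$X$ of $Y$ in which the two components bound disjoint Lagrangian disks.
This link between fillings and disks is familiar from the work of
Conway--Etnyre--Tosun \cite{CET}.  Avdek--Li--Zhou \cite{ALZ} apply
Floer theory to such a disk in order to obstruct fillings of
$(+1)$-surgeries in all dimensions.  What we need is a link that bounds
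no pair of disjoint disks, but that comes apart after a subcritical
surgery.

To build it, we pull a thin ``tongue'' out of one component along a
Legendrian disk, and we let this disk touch the other component in a
copy $A$ of the exterior of the trefoil knot.  A meridian of $A$ bounds
a disk on either component.  The two disks form a sphere
$\sigma\in\pi_2(Y)$, which we are free to prescribe.  If $\sigma=0$, the
$h$-principle for isotropic surfaces allows us to withdraw the tongue.
Hence a surgery that kills $\sigma$ undoes the construction.

On the other hand, we will see that the Floer homology of any two disks
bounded by the link contains $H_*(A,\text{meridian})$ as a direct
summand.  With ordinary coefficients this group vanishes.  But if Floer
homology is twisted by a class in $H^2(X)$ that is nonzero on $\sigma$,
then the coefficients on $A$ become a local system.  The group is then
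nonzero whenever the monodromy is a root of the Alexander polynomial.
It remains to know that the unknown filling $X$ carries such a class,
and this is exactly what the theorem of Ghiggini, Niederkr\"uger and
Wendl provides.

Several ingredients have precedents.  Encoding Legendrian linking in the
sublevel sets of a function goes back to Eliashberg--Gromov \cite{EG},
and Lazarev--Sylvan \cite{LS} used it to produce Lagrangian disks whose
Floer theory depends on the coefficients.  Ritter \cite{Rit} and
Murphy--Siegel \cite{MS} showed that twisting by a class in $H^2$ can
change Floer-theoretic invariants drastically.  Our direct sum
decomposition is a version of the fact that exact Lagrangian $1$-handles
at infinity give direct sums in the Fukaya category \cite{GPS}.

Section~\ref{sec:tongues} collects the facts about surgery that we use
and introduces tongues.  The link is constructed in
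Section~\ref{sec:link}, and Section~\ref{sec:strips} shows that it
obstructs disjoint disks.  The results stated above are proved in
Section~\ref{sec:proofs}.  An appendix explains why Floer homology is
defined in our setting.

\section{Contact surgeries and Legendrian tongues}\label{sec:tongues}

From now on $n\ge4$, contact manifolds have dimension $2n-1$, and
$m=n-1$.

\subsection{Facts about surgery}

We use the following standard results.

\begin{itemize}
\item[(S1)] Let $\Lambda_1,\Lambda_2\subset Y$ be disjoint parametrized
  Legendrian spheres.  Contact $(+1)$-surgery along them gives a contact
  manifold $Y(\Lambda_1,\Lambda_2)$, which depends only on the
  Legendrian isotopy class of the link.  It is the concave end of a
  Weinstein cobordism with convex end $Y$, consisting of two $n$-handles
  with belt spheres $\Lambda_1,\Lambda_2$.  Conversely, if $Y$ is
  obtained from $N$ by two surgeries of index $n$ with belt spheres
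  $F_1,F_2$, then $Y(F_1,F_2)\cong N$.  See \cite{CoE}.
\item[(S2)] For $1\le j<n$ one can perform, inside any Darboux ball, a
  surgery of index $j$ followed by a surgery of index $j+1$ that
  restores the original contact manifold.  The attaching sphere of the
  second surgery meets the belt sphere of the first transversely in one
  point.  See \cite[\S12.6]{CE}.  We call this a \defin{cancelling pair}.
\item[(S3)] Isotropic embeddings of manifolds of dimension less than $m$
  satisfy the relative $h$-principle, both for existence and for
  isotopy \cite[Theorem~7.11]{CE}.
\end{itemize}

\begin{theorem}[{\cite[Theorem~1.2(a)]{GNW}}]\label{thm:GNW}
  Let $Y$ be a closed contact manifold obtained by a contact surgery of
  index $k<n$ with belt sphere $S$, and let $X$ be a semipositive weak
  filling of $Y$.  Then $[S]=0$ in $H_{2n-k-1}(X;\ZZ)$.
\end{theorem}

By Poincar\'e--Lefschetz duality, the conclusion says that the class in
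$H^k(Y;\ZZ)$ dual to $S$ extends over $X$.

\subsection{Flaps and tongues}

Give $J^1\RR^m$ the contact form $dz-y\,dx$.  If $0$ is a regular value
of a function $a(x)$, let $\Lambda(a)$ be the Legendrian whose front is
$z=\pm a^{3/2}$ over $\{a\ge0\}$.  Near any of its points, a Legendrian
looks like the cusp edge $\Lambda(-x_1)$ in a suitable Darboux chart.
Let $H=\{|x|\le1,\ x_1\ge0\}$, viewed as part of the zero section.

\begin{definition}
  Let $F_1,F_2\subset Y$ be disjoint Legendrian spheres.  A \defin{flap}
  on $F_2$ is a contact embedding into $Y$ of a contractible
  neighborhood of $H\subset J^1\RR^m$, under which $F_2$ pulls back to
  $\Lambda(-x_1)$.  The flap \defin{touches $F_1$ along $(A,G)$} if
  $A=H\cap F_1$ lies in the interior of $H$, and near $A$ the sphere
  $F_1$ is the $1$-jet of $-G$, where $G$ is a function with critical
  set $A$ and $G|_A=0$.
\end{definition}

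By the Legendrian neighborhood theorem, a flap can be specified by a
Legendrian embedding of $H$ that meets $F_2$ only in the flat face,
together with a chart of the required kind near that face.

Fix a flap touching $F_1$ along $(A,G)$.  A \defin{profile} is a
function $\ell\ge-x_1$ that equals $-x_1$ outside a compact subset of
the open unit ball, is positive on $A$, and has $\p_{x_1}\ell<0$.
Profiles form a nonempty convex set.  For $\delta>0$ choose
$\psi_\delta\colon\RR\to\RR$ with $0\le\psi_\delta'\le1$, such that
$\psi_\delta(s)=s$ for $s\le\delta/2$ and $\psi_\delta(s)=\delta$ for
$s\ge2\delta$.  For any function $b\ge-x_1$ put
\begin{equation}\label{eq:truncate}
  b_\delta=-x_1+\psi_\delta(b)-\psi_\delta(-x_1).
\end{equation}
This function has the same sign as $b$ and agrees with $b$ near its zero
set.  It equals $-x_1$ wherever $b=-x_1$ or $x_1\le-2\delta$.  Elsewhere
it is at most $3\delta$, and its first derivatives are bounded
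independently of $\delta$.

So for small $\delta$ we can replace $\Lambda(-x_1)\subset F_2$ by
$\Lambda(\ell_\delta)$.  The result is a Legendrian sphere $\Lambda$
that lies as close as we like to $F_2\cup H$.  We call it the
\defin{tongue} of the flap.  The functions
\begin{equation}\label{eq:retract}
  \ell^\tau=(1-\tau)(-x_1)+\tau\ell,\qquad 0\le\tau\le1,
\end{equation}
define in the same way a Legendrian isotopy $\Lambda^\tau$ from $F_2$ to
$\Lambda$.  We use it to parametrize $\Lambda$.

This isotopy passes through $F_1$, but $\Lambda$ itself is disjoint from
$F_1$.  Away from $A$ this holds because $\delta$ is small.  Near $A$
the tongue consists of the two sheets $\{y=0,\ z=\pm\delta^{3/2}\}$,
while $y=0$ implies $z=0$ on $F_1$.  The same argument applies in
compact families.  Hence the isotopy class of the parametrized link
$(F_1,\Lambda)$ does not depend on $\ell$ or $\delta$, and it is
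unchanged when the flap is deformed through flaps that touch $F_1$ along
$(A,G)$.  If $A$ is empty, the link is isotopic to $(F_1,F_2)$.

\subsection{Lagrangian disks bounded by a tongue}\label{sec:disks}

Let $X=W\cup C$, where $W$ is a strong filling of a contact manifold $M$
and $C$ is a Liouville cobordism from $M$ to $Y$.  Write $\widehat X$
for the completion and $X^+=\widehat X\setminus W$.  The symplectic form
is $d\lambda$ on $X^+$.  On the cylindrical end we have
$\lambda=\rho\alpha$, where $\alpha$ is a contact form on $Y$ and $\rho$
is the radial coordinate.  We take $\alpha$ to be a constant multiple of
$dz-y\,dx$ near $H$.  Making the constant large moves $\{\rho\ge1\}$ as
far out as we wish, and we suppress it in formulas.

A Lagrangian $D\subset X^+$ is \defin{admissible} if it is closed as a
subset of $\widehat X$, is diffeomorphic to $\RR^n$, and has
$\lambda|_D=df_D$ with $f_D$ compactly supported.  Outside a compact set
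it is then the cylinder over a Legendrian, its \defin{end}.  The next
lemma rearranges a disk whose end is a tongue, so that the tip of the
tongue is born separately and joins the rest only later.

\begin{lemma}\label{lem:split}
  Let $\delta$ be small, and let $D_1,D_2$ be admissible with ends $F_1$
  and $\Lambda$.  For a suitable choice of the constant, $D_1$ is
  cylindrical with $f_{D_1}=0$ on $\{\rho\ge1\}$, and there is a
  compactly supported isotopy of admissible Lagrangians from $D_2$ to a
  Lagrangian $D$ with the following properties.
  \begin{itemize}
  \item[(i)] $f_D=0$ on $\{3\le\rho\le4\}$, and $D$ is disjoint from
    $D_1$ on $\{\rho\ge3\}$.
  \item[(ii)] The part of $D$ on or below the level $\rho=4$ is a
    disjoint union of two compact sets $D^\flat$ and $\Delta$.  We have
    $\Delta\cap D_1=\{\rho_0\}\times A$ for some $\rho_0\in(2,3)$.
  \item[(iii)] Near $\{\rho_0\}\times A$ we have $\Delta=\{y=0,\
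    \rho=\varphi(z)\}$, with $\varphi(0)=\rho_0$ and $\varphi'(0)=0$.
  \item[(iv)] Every loop in $\{\rho_0\}\times A$ bounds a disk in $D$
    that lies over the chart of the flap.
  \end{itemize}
\end{lemma}

\begin{proof}
  Let $a(x,\rho)$ be a function with $\p_\rho a\ge0$ for which $0$ is a
  regular value.  Let $L(a)$ be the closure of
  \[
    \bigl\{(\rho,x,y,z)\bigm| a>0,\
    (y,z)=\pm\bigl(\p_xa^{3/2},\,\p_\rho(\rho a^{3/2})\bigr)\bigr\}.
  \]
  With $p=\rho y$ we have $\lambda=d(\rho z)-(p\,dx+z\,d\rho)$.  In
  these cotangent coordinates $L(a)$ has the generating family
  $\rho(3a\vartheta-\vartheta^3)/2$ with fiber variable $\vartheta$, so
  it is an immersed exact Lagrangian; compare \cite{BST}.  It is
  embedded, because $z$ has opposite signs on its two branches where
  $a>0$.  The form $\lambda$ has the primitive
  $\pm\rho^2\p_\rho a^{3/2}$ on it.  This vanishes wherever $a$ does not
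  depend on $\rho$, and there $L(a)$ is the cylinder over $\Lambda(a)$.
  We will use $a=b_\delta$ for $b$ in a compact family.  For small
  $\delta$, all these Lagrangians project into a small neighborhood of
  $F_2\cup H$, and we extend them by the cylinder over $F_2$.

  Extend the isotopy $\Lambda^\tau$ to a contact isotopy, lift it to the
  cylindrical end and cut it off.  This gives admissible Lagrangians
  $D^\tau$ with ends $\Lambda^\tau$ and with $D^1=D_2$.  Choose the
  constant so that they and $D_1$ are cylindrical, with vanishing
  primitive, for $\rho\ge1/2$.  Let $\chi(\rho)$ be $0$ for $\rho\le1$
  and $1$ for $\rho\ge5$, with $\chi'>0$ in between.  Replace the part
  $\{\rho\ge1\}$ of $D^\tau$ by $L(b_\delta)$, where
  $b=\ell^{\tau+(1-\tau)\chi(\rho)}$.  The resulting Lagrangians all
  have the end $\Lambda$.  They form an isotopy from $D_2$ to the union
  of $D^0$ below the level $\rho=1$ with $L(b'_\delta)$ above it, where
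  $b'=\ell^{\chi(\rho)}$.

  Next choose functions $-x_1\le\ell_1\le\ell_2\le\ell$ as follows.
  Both $\ell_1$ and $\ell_2$ equal $-x_1$ outside a small compact
  neighborhood of $A$ in $\{x_1>0\}$, and $\ell_1$ is negative in that
  neighborhood.  Near $A$ we have $\ell_1=-c$ and $\ell_2=c$ for a small
  $c>0$, and $0$ is a regular value of $\ell_2$.  Let $b''(x,\rho)$ be
  $-x_1$ for $\rho\le1$, $\ell_1$ for $\rho=2$, $\ell_2$ for
  $3\le\rho\le4$, and $\ell$ for $\rho\ge5$.  On the three remaining
  open intervals, let it run along the straight segment between its end
  values with positive speed.

  We claim that $0$ is a regular value of $(1-s)b'+sb''$ for all
  $s\in[0,1]$.  Consider a zero at which the $\rho$-derivative vanishes.
  Two ordered functions that agree at a point have the same differential
  there.  So at this zero, the value and the $x$-differential of our
  function are those of one of $-x_1,\ell_1,\ell_2,\ell$, and each of
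  these has $0$ as a regular value.  This proves the claim.  We may
  therefore deform $L(b'_\delta)$ to $L(b''_\delta)$, and we call the
  result $D$.

  For $\rho\le4$, the region $\{b''\ge0\}$ is the disjoint union of
  $\{x_1\le0\}$ and a piece near $A$.  Let $\Delta$ be the part of $D$
  over the second piece, and let $D^\flat$ be the rest.  Since $\delta$
  is small, $L(b''_\delta)$ can meet $D_1$ only over points $x$ near
  $A$.  There $b''_\delta$ is independent of $x$ wherever it is
  nonnegative, and it has a single, simple zero $\rho_0\in(2,3)$.  Thus
  $y=0$ on this part of $D$, and $z=0$ only at $\rho=\rho_0$.  This
  gives (i)--(iii).  For (iv), push the loop along the upper branch to
  the level $\rho=5$, and contract it in the upper sheet of the tongue.
\end{proof}

\section{A Legendrian link built from the trefoil}\label{sec:link}

\subsection{A function whose critical set is a knot exterior}

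Use coordinates $q=(q_1,q_2,q_3)$ on $\RR^3$, and let
$Z=[-1,1]\times\DD^2$.  Let $\gamma$ be a long trefoil that agrees with
the $q_1$-axis outside a compact subset of the interior of $Z$.  Remove
a thin open tube around $\gamma$ from $Z$, and call the result $A$.  The
inclusion $A\subset\RR^3\setminus\gamma$ is a homotopy equivalence, and
$H_1(A)=\ZZ$ is generated by a meridian $\mu$.

\begin{lemma}\label{lem:g}
  There is a function $g\colon\RR^3\to\RR$ that equals $q_1$ outside a
  compact set, has positive derivative along $\gamma$, has critical set
  $A$, and vanishes on $A$.  Let $\lL$ be a rank one local system of
  $\FF_4$-vector spaces on $\RR^3\setminus\gamma$ with monodromy $t\ne1$
  around $\mu$.  Then for all $c>0$,
  \begin{equation}\label{eq:alex}
    H_*\bigl(\{g\le c\}\setminus\gamma,\,
    \{g\le-c\}\setminus\gamma;\,\lL\bigr)\ne0 .
  \end{equation}
\end{lemma}

\begin{proof}
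  Let $f(q_1)$ vanish on $[-1,1]$, have positive derivative elsewhere,
  and equal $q_1$ for $|q_1|\ge2$.  Let $\beta(q_2,q_3)\in[0,1]$ have
  compact support, with $\beta^{-1}(1)=\DD^2$.  The function
  $g_0=\beta f+(1-\beta)q_1$ vanishes on $Z$ and has $\p_{q_1}g_0>0$
  off $Z$.  Choose coordinates $(s,r)\in\RR\times\RR^2$ on the tube,
  with $s=q_1$ outside the interior of $Z$.  Then $g_0=f(s)$ on the
  tube.  Put $g=g_0+\eta\,f_1(s)f_2(r)$, where $f_1$ has compact
  support, $f_1'>0$ on $[-1,1]$, and $f_2\ge0$ is a smooth function that
  is positive exactly on the open tube.  For small $\eta>0$ we have
  $\p_sg>0$ on the tube.  So $g$ has the required properties.

  Since $0$ is the only critical value and $g$ increases along $\gamma$,
  the group in \eqref{eq:alex} does not depend on $c$.  Taking $c$ large
  identifies it with $H_*(A,\mu;\lL)$.  As $t\ne1$, we have
  $H_*(\mu;\lL)=0$.  The Alexander module of the trefoil is
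  $\ZZ[t^{\pm1}]/(t^2-t+1)$, and $t^2-t+1=0$ for both elements of
  $\FF_4\setminus\{0,1\}$.  Hence $H_1(A;\lL)\ne0$.
\end{proof}

On $\RR^m=\RR^3\times\RR^{m-3}$, with coordinates $(q,v)$, define
\begin{equation}\label{eq:G}
  G_0=q_1+|v|^2,\qquad G=G_0+\chi_0(v)\bigl(g(q)-q_1\bigr).
\end{equation}
Here $\chi_0$ has compact support, equals $1$ for $|v|\le1$, and varies
so slowly that $\p_vG\ne0$ for $v\ne0$.  Then $G=G_0$ outside a compact
set, the critical set of $G$ is $A=A\times\{0\}$, and $G=g+|v|^2$ near
$A$.  From now on $(A,G)$ denotes this particular pair, up to a change
of coordinates near $A$.

If a flap touches $F_1$ along $(A,G)$, then $\mu$ bounds a disk in $H$
and a disk in $F_1$.  Their union is the \defin{sphere of the flap}.
Its homotopy class does not depend on the disks, because
$\pi_2(F_1)=0$.

\subsection{The untwisted flap}

\begin{lemma}\label{lem:trivial}
  Let $F_1,F_2$ be disjoint Legendrian spheres in a connected contact
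  manifold.  There is a flap $H_0$ on $F_2$ that touches $F_1$ along
  $(A,G)$, whose sphere is nullhomotopic, and whose link $(F_1,\Lambda)$
  is Legendrian isotopic to $(F_1,F_2)$.
\end{lemma}

\begin{proof}
  Let $K$ be the support of $G-G_0$.  Choose a compactly supported
  function $\theta\ge0$ with $|d\theta|<1$ that is constant near $K$,
  with value larger than $\max_K(|G|+|G_0|)$.  For $0<\epsilon\le1$ and
  $0\le s\le1$, consider the pairs of functions
  \begin{equation}\label{eq:moves}
    G\pm(\epsilon+s\theta),\qquad
    (1-s)G+sG_0\pm(\epsilon+\theta),\qquad
    G_0\pm\bigl(\epsilon+(1-s)\theta\bigr).
  \end{equation}
  None of them has $0$ as a critical value.  Indeed, off $K$ their
  $q_1$-derivatives are positive.  On $K$, the first pair has the
  critical values $\pm(\epsilon+s\theta)$, the second pair does not
  vanish, and the third pair has no critical points.

  Let $B$ be a cube with the support of $\theta$ in its interior.  Let
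  $U\subset J^1\RR^m$ be a compact box over the interior of $B$ that
  contains the $1$-jets of all the functions \eqref{eq:moves} over the
  support of $\theta$.  By rescaling a Darboux chart at a point of
  $F_1$, we find a chart that is disjoint from $F_2$, in which $F_1$ is
  the zero section, and which contains $U$ and the Legendrian disk
  $j^1G|_B$.  Take a small flap on $F_2$.  Join its round face to the
  boundary of $j^1G|_B$ by an isotropic arc that otherwise avoids $U$,
  $F_1$, $F_2$ and both disks, and thicken the arc to a narrow
  Legendrian strip.  The union is a flap $H_0$ touching $F_1$ along
  $(A,G)$.  Over $B$ we take its chart to be the given one composed with
  the shear $(y,z)\mapsto(y+dG,z+G)$.  The sphere of $H_0$ lies in a
  Darboux chart, so it is nullhomotopic.

  Use a profile that is positive on $B$.  Over $B$, the tongue then
  consists of the $1$-jets of $G\pm\epsilon$ with
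  $\epsilon=\delta^{3/2}$.  The three families \eqref{eq:moves} move it,
  in the complement of $F_1$, to the tongue of the flap obtained by
  replacing $G$ with $G_0$.  They preserve the base coordinates, and
  hence the parametrization.  The new flap is disjoint from $F_1$, so
  its link is isotopic to $(F_1,F_2)$.
\end{proof}

\subsection{Twisting by a sphere}

The set $P=(\gamma\times\RR^{m-3})\cap B$ is a properly embedded
$(m-2)$-disk in $B\subset H_0$, and we may assume that the strip is
attached away from it.  Let $\DD^2\times P$ be a closed tubular
neighborhood disjoint from $A$, and let $H^\circ$ be the closure of its
complement in $H_0$.  Let $e_0=\DD^2\times\{\mathrm{pt}\}$ be a fiber
over an interior point of $P$.  By shrinking $P$ we deform $H_0$ inside
itself to
\[
  H^\circ\cup\bigl(e_0\times\DD^{m-2}_\epsilon\bigr),
\]
with corners rounded.  The deformation is fixed near $A$ and near the
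flat face.  So we may regard the flap as $H^\circ$ together with an
arbitrarily thin $2$-handle with core $e_0$.  We now reroute this handle.

Let $e$ be an embedded isotropic disk that agrees with $e_0$ near its
boundary and whose interior avoids $F_1\cup F_2\cup H^\circ$.  Let
$\sigma(e)\in\pi_2(Y)$ be the class of $e\cup(-e_0)$, and suppose that
$c_1(\sigma(e))=0$.  The product framing of $e_0$ in $H_0$ is a complex
trivialization of the conformal symplectic normal bundle of $e_0$.  Its
restriction to the boundary extends over $e$ because $c_1(\sigma(e))=0$.
The extension is unique up to homotopy because $\pi_2(U(m-2))=0$.  The
isotropic neighborhood theorem now thickens $e$ to a Legendrian
$e\times\DD^{m-2}_\epsilon$ that agrees with the old handle near
$\p e\times\DD^{m-2}_\epsilon$.  We obtain a flap
\[
  H_e=H^\circ\cup\bigl(e\times\DD^{m-2}_\epsilon\bigr)
\]
that touches $F_1$ along $(A,G)$.  Since $\mu$ is homotopic to $\p e$ in
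$H^\circ$, the sphere of this flap is $\pm\sigma(e)$.  Denote its tongue
by $\Lambda_e$.

\begin{proposition}\label{prop:link}
  \begin{itemize}
  \item[(a)] Every $\sigma\in\pi_2(Y)$ with $c_1(\sigma)=0$ equals
    $\sigma(e)$ for some disk $e$ as above.
  \item[(b)] If $\sigma(e)=0$, then $(F_1,\Lambda_e)$ and $(F_1,F_2)$
    are isotopic as parametrized Legendrian links.
  \item[(c)] In every case they are smoothly isotopic as framed
    parametrized links.
  \end{itemize}
\end{proposition}

\begin{proof}
  The set $F_1\cup F_2\cup H^\circ$ has codimension $n\ge4$, so removing
  it does not change $\pi_1$ or $\pi_2$.  In dimension at least seven,
  each homotopy class of disks relative to a collar of the boundary
  contains exactly one smooth isotopy class of embeddings.  The space of
  isotropic $2$-frames in a contact hyperplane is homotopy equivalent to
  $U(m)/U(m-2)$, which is $2$-connected.  The space of all $2$-frames in
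  $\RR^{2n-1}$ is $4$-connected.  Hence every such embedding has a
  formal isotropic structure, and every smooth isotopy between two
  isotropic disks underlies a formal isotropic isotopy between them.

  Now (S3) gives (a).  If $\sigma(e)=0$, it also gives an isotropic
  isotopy from $e$ to $e_0$ that is fixed near the boundary and
  otherwise avoids $F_1\cup F_2\cup H^\circ$.  The normal framings are
  unique up to homotopy, so for small $\epsilon$ this isotopy thickens
  to a deformation from $H_e$ to $H_{e_0}$ through flaps touching $F_1$
  along $(A,G)$.  Part (b) follows from Lemma~\ref{lem:trivial}.

  For (c), note that $dG$ has total index zero around the connected set
  $A$, because $G=G_0$ outside a compact set.  So there is a small
  $1$-form $\nu$ such that $dG+\nu$ has no zeros, supported in a
  neighborhood of $A$ on which $|G|<\delta^{3/2}$.  In the chart of
  $H_e$, move $F_1$ through the submanifolds $\{z=-G,\ y=-dG-s\nu\}$,
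  $0\le s\le1$.  They avoid $\Lambda_e$, and the last one avoids $H_e$.
  Now decrease $\delta$, withdraw the tongue by \eqref{eq:retract}, and
  move $F_1$ back.  The second component has moved by a Legendrian
  isotopy, and the first by an isotopy followed by its inverse.  So the
  framings are preserved.
\end{proof}

\section{The holomorphic strips near the knot exterior}\label{sec:strips}

We return to the manifold $X=W\cup C$ of \S\ref{sec:disks}, and assume
that $W$ is semipositive.

\subsection{Twisted Floer homology}

Fix a class $\kappa\in H^2(X;\ZZ)$, a complex line bundle on
$\widehat X$ with first Chern class $\kappa$, and a generator $\zeta$ of
$\FF_4^\times$.  Let $L_1,L_2$ be admissible Lagrangians with disjoint
ends that intersect transversely.  Choose nowhere vanishing sections of
the line bundle over $L_1$ and $L_2$.  At each intersection point,
connect the two sections by a path of nonzero vectors.  Every strip $u$
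with boundary on $L_1$ and $L_2$ then has a relative Chern number
$\kappa(u)\in\ZZ$.

The Floer complex $CF(L_1,L_2)$ is generated by $L_1\cap L_2$ over the
Novikov field with ground field $\FF_4$ and variable $T$.  Its
differential counts rigid holomorphic strips with the weights
\[
  \zeta^{\kappa(u)}\,T^{\omega(u)} .
\]
Since the characteristic is two, no orientations are needed.  We use
almost complex structures that are of \defin{contact type}, meaning
$\lambda\circ J=d\rho$, near infinity and on a collar of $M$ (with its
own radial coordinate).  Appendix~\ref{app} explains why the homology
$HF(L_1,L_2)$ is defined, is independent of these choices, and is
invariant under compactly supported isotopies of admissible Lagrangians.

Our control over strips comes from the following form of the integrated
maximum principle of Abouzaid--Seidel \cite[Lemma~7.2]{AS}.  The
\defin{action} of an intersection point is the value of
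$f_{L_1}-f_{L_2}$ there.

\begin{lemma}\label{lem:stokes}
  Let $u$ be a holomorphic strip, disk or sphere, with boundary on
  $L_1\cup L_2$.  Let $\Sigma$ be a level set of $\rho$, in the collar
  of $M$ or in the cylindrical end, that is transverse to $u$ and to its
  boundary.  Assume that $J$ is of contact type along $\Sigma$, and that
  $f_{L_i}=0$ on $L_i\cap\Sigma$.  Let $u^+$ be the part of $u$ above
  $\Sigma$.
  \begin{itemize}
  \item[(a)] If $u$ has no asymptotic point on or above $\Sigma$, then
    $u^+$ is empty or $u$ is constant.
  \item[(b)] If $u$ is a strip with both asymptotic points above
    $\Sigma$, then the area of $u^+$ is at most the absolute value of
    the difference of their actions.
  \end{itemize}
\end{lemma}

\begin{proof}
  The area of $u^+$ is the integral of $\lambda$ over its boundary.  Let
  $\tau$ be a positively oriented tangent vector to the part of the
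  boundary that maps to $\Sigma$.  Then $j\tau$ points inward, so
  $\lambda(du\,\tau)=-d\rho(du\,j\tau)\le0$.  The boundary arcs on $L_i$
  contribute the values of $f_{L_i}$ at their endpoints, and these
  vanish except at the asymptotic points.
\end{proof}

\subsection{The obstruction to disjoint disks}

\begin{proposition}\label{prop:obstruction}
  Let $\Lambda$ be the tongue of a flap that touches $F_1$ along the
  pair $(A,G)$ of \eqref{eq:G}, and let $\sigma$ be the sphere of the
  flap.  If $F_1$ and $\Lambda$ are the ends of disjoint admissible
  Lagrangians $D_1$ and $D_2$, then $\kappa(\sigma)$ is divisible by $3$
  for every $\kappa\in H^2(X;\ZZ)$.
\end{proposition}

\begin{proof}
  An isotopy of the link extends to an ambient isotopy, which keeps the
  two disks disjoint.  So we may assume that $\delta$ is as small as
  Lemma~\ref{lem:split} requires.  Let $D$ be the Lagrangian given by
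  that lemma, and write $\bar A=\{\rho_0\}\times A$.  By invariance,
  \begin{equation}\label{eq:zero}
    HF(D_1,D)=HF(D_1,D_2)=0 .
  \end{equation}

  \textbf{(i) A direct summand.}
  Make $D$ transverse to $D_1$ by a small Hamiltonian perturbation below
  the level $\rho=3$.  On $\Delta$ the perturbation is supported near
  $\bar A$, and it will be specified in step (iii).  Choose $J$ to be of
  contact type on $\{3\le\rho\le4\}$ as well.  By
  Lemma~\ref{lem:split}(i) and Lemma~\ref{lem:stokes}(a), every strip
  stays below the level $\rho=4$.  Its boundary component on $D$ is
  connected, and so lies either in $D^\flat$ or in $\Delta$.  The
  intersection points near $\bar A$ therefore span a direct summand
  $CF_A$ of the Floer complex.  By \eqref{eq:zero}, $CF_A$ is acyclic.

  \textbf{(ii) A local model.}
  Near $\bar A$, apply the shear $(y,z)\mapsto(y+dG,z+G)$, and set
  $p=\rho y$ and $w=\rho-\rho_0+z$.  Then $(x,w;p,z)$ are cotangent
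  coordinates in which $D_1$ is the zero section.  Before the
  perturbation,
  \[
    \Delta=\bigl\{p=\rho\,dG,\ \rho=\varphi(z-G)\bigr\}.
  \]
  Since $\varphi'(0)=0$, this is near $\bar A$ the graph of $dh$ for a
  function $h(x,w)$ that vanishes on $\bar A$ and satisfies $\p_wh=z$
  and $\p_xh=\rho\,dG$.  We have $\p_w^2h=1$ on $\bar A$.  On the
  fiberwise critical locus $\{z=0\}$ we have $dh=\varphi(-G)\,dG$, so
  that $h=\Phi(G)$ there, with $\Phi(0)=0$ and $\Phi'>0$.  Recall that
  $G=g(q)+|v|^2$ near $A$.  The Morse lemma with parameters, applied to
  the variables $(v,w)$, gives coordinates
  $(q,r)\in\RR^3\times\RR^{n-3}$ on $D_1$ near $\bar A$ in which
  \[
    h=\Phi\bigl(g(q)\bigr)+\epsilon|r|^2 .
  \]
  By rescaling $r$ we can make $\epsilon>0$ as small as we like.  The
  function $g$ vanishes to infinite order on $A$, because $A$ is the
  closure of its interior.  We can therefore identify a neighborhood of
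  $\bar A$ in $D_1$ with an open subset of a fixed flat torus and, after
  shrinking this neighborhood, extend $h$ to an arbitrarily $C^2$-small
  function on the torus.

  \textbf{(iii) Strips are gradient lines.}
  We recall a theorem of Floer \cite{Flo}.  For a sufficiently
  $C^2$-small Morse function on a closed Riemannian manifold, the strips
  between the zero section and the graph of its differential correspond
  bijectively to its gradient lines.  Each strip lies over its gradient
  line, and the strips are regular if the flow is Morse--Smale.  The
  almost complex structures $J_t$ in this statement are defined locally
  in terms of the metric and the function.

  We apply this to $h$, after perturbing $\Phi\circ g$ and the metric
  near $A$ so that the flow is Morse--Smale.  This specifies the
  perturbation of $\Delta$.  We use Floer's $J_t$ on a fixed small
  neighborhood $V\subset X^+$ of $\bar A$.

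  As the perturbation tends to zero, so do the action differences
  between the generators of $CF_A$.  By Lemma~\ref{lem:stokes}(b),
  applied in the collar of $M$, a strip between two of these generators
  has arbitrarily small area inside $V$.  On the other hand, the two
  Lagrangians are fixed and disjoint on a shell in $V$ that surrounds
  $\bar A$.  By the monotonicity lemma \cite{Sik}, a strip that crosses
  this shell has area in $V$ bounded below by a positive constant.  So
  for small perturbations, all strips of $CF_A$ stay in $V$.  The same
  holds in the cotangent bundle of the torus.  Hence these strips
  correspond exactly to the gradient lines between the critical points
  near $\bar A$, and those lie in $\{r=0\}$.

  \textbf{(iv) The weights.}
  The area of each of these strips is a difference of critical values,
  so rescaling the generators removes the powers of $T$.  Near $\bar A$,
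  the ratio of the two chosen sections of the line bundle is a map to
  $\mathbb C^*$.  The number $\kappa(u)$ is its winding number along the
  gradient line, closed up by the chosen paths.  Thus
  $\zeta^{\kappa(u)}$ is parallel transport in a rank one local system
  $\lL$ near $A$.  The two sections extend over disks bounded by $\mu$
  in $D_1$ and in $D$ respectively.  By Lemma~\ref{lem:split}(iv), the
  union of these disks represents $\pm\sigma$.  So $\lL$ has monodromy
  $\zeta^{\pm\kappa(\sigma)}$ around $\mu$.

  We conclude that $CF_A$ is the Morse complex of a small perturbation
  of $\Phi\circ g$, with coefficients in $\lL$, tensored with the
  Novikov field.  The function $g$ has no critical points outside $A$,
  and it admits a gradient-like vector field that is tangent to $\gamma$
  and equal to $\p_{q_1}$ at infinity.  So this Morse complex computes
  the group \eqref{eq:alex}, or its dual, depending on conventions.
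  Since $CF_A$ is acyclic, Lemma~\ref{lem:g} forces
  $\zeta^{\kappa(\sigma)}=1$.
\end{proof}

\section{Non-fillable manifolds with fillable subcritical surgeries}
\label{sec:proofs}

Given $N$, perform surgeries of index $n$ along two disjoint Legendrian
unknots.  Call the result $N^+$ and the belt spheres $F_1,F_2$.  By
(S1), we have $N^+(F_1,F_2)\cong N$.  Fix a flap $H_0\subset N^+$ as in
Lemma~\ref{lem:trivial}.  The Darboux balls used below are disjoint from
$F_1$, $F_2$, $H_0$ and the isotopy in that lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Choose a cancelling pair of indices $2$ and $3$ in a Darboux ball of
  $N^+$.  Let $Y$ be the result of the first surgery, with belt sphere
  $S$.  Let $\Sigma\subset Y$ be the attaching sphere of the second
  surgery, and let $\sigma\in\pi_2(Y)$ be its class.  Then
  $\sigma\cdot S=\pm1$.  Moreover $c_1(\sigma)=0$, because $\Sigma$ is
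  an isotropic sphere with trivial conformal symplectic normal bundle.
  By Proposition~\ref{prop:link}(a) there is a disk $e$ with
  $\sigma(e)=\sigma$.  By general position we may assume that $e$, and
  hence $H_e$ and $\Lambda_e$, avoid $\Sigma$.  Define
  \[
    M=Y(F_1,\Lambda_e).
  \]
  By Proposition~\ref{prop:link}(c), $M$ is diffeomorphic to
  $Y(F_1,F_2)\cong N\conSum(\SS^2\times\SS^{2n-3})$.

  The isotropic sphere $\Sigma$ persists in $M$.  Surgeries with
  disjoint supports commute, and surgery on $Y$ along $\Sigma$ gives
  $N^+$.  So surgery on $M$ along $\Sigma$ gives $N^+(F_1,\Lambda_e)$.
  The class $\sigma(e)$ vanishes in $N^+$, and therefore
  Proposition~\ref{prop:link}(b) yields
  \[
    N^+(F_1,\Lambda_e)\cong N^+(F_1,F_2)\cong N .
  \]
  This proves (a).

  Now suppose that $W$ is a semipositive strong filling of $M$.  After
  rescaling, attach the Weinstein cobordism of (S1) to obtain a strong
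  filling $X$ of $Y$.  It is semipositive, since $\pi_2(W)\to\pi_2(X)$
  is surjective.  The completed cocores of the two handles are disjoint
  admissible Lagrangians with ends $F_1$ and $\Lambda_e$.  By
  Theorem~\ref{thm:GNW}, the class dual to $S$ extends to some
  $\kappa\in H^2(X;\ZZ)$.  Then $\kappa(\sigma)=\pm1$, which contradicts
  Proposition~\ref{prop:obstruction}.
\end{proof}

For the corollaries we use \cite[Remark~2.11]{MNW}: a weak filling whose
symplectic form is exact on the boundary becomes a strong filling after
a suitable collar is attached.  This affects neither asphericity nor
semipositivity.

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
  Apply Theorem~\ref{thm:main} to the standard sphere.  The group
  $H_2(M)$ is generated by a sphere, so the symplectic form of an
  aspherical weak filling would be exact on $M$.  This is excluded by
  Theorem~\ref{thm:main}(b).
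\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
  Take $M$ from Theorem~\ref{thm:main}, and suppose that a semipositive
  strong filling of $N$ consists of a weak filling $W$ of $M$ and the
  handle.  As a subdomain, $W$ is semipositive.  Up to homotopy, the
  cobordism between $M$ and $N$ is obtained by attaching a $(2n-3)$-cell
  to $N$.  Since the symplectic form is exact on $N$, it is exact on
  this cobordism, and hence on $M$.  This contradicts
  Theorem~\ref{thm:main}(b).
\end{proof}

A surgery of index two does not kill any class in $H_2$.  It can kill a
class in $\pi_2$, however, and we detect that class in a double cover.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
  In two disjoint Darboux balls of $N^+$, choose cancelling pairs of
  indices $(1,2)$ and $(2,3)$.  Let $Y$ be the result of the first
  surgery of each pair, with belt spheres $S_1$ and $S_2$.  Let
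  $a\in\pi_1(Y)$ and $b\in\pi_2(Y)$ be the classes of the attaching
  spheres of the two remaining surgeries, and put
  \[
    \sigma=b-a\cdot b\in\pi_2(Y).
  \]
  Then $c_1(\sigma)=0$.  Choose a disk $e$ with $\sigma(e)=\sigma$ that
  avoids the attaching circle representing $a$, and let
  $M=Y(F_1,\Lambda_e)$.  By Proposition~\ref{prop:link}(c), $M$ is
  diffeomorphic to $N_1\conSum(\SS^1\times\SS^{2n-2})$.  The surgery of
  index $2$ along that circle kills $a$, and therefore kills $\sigma$.
  As before, Proposition~\ref{prop:link}(b) shows that it turns $M$ into
  $N_1$.

  Suppose that $M$ has a semipositive strong filling, and form $X$ and
  the two cocores as above.  By Theorem~\ref{thm:GNW}, the class dual to
  $S_1$ extends to $H^1(X;\ZZ)$.  Its reduction modulo $2$ defines a
  double cover $\widetilde X$ in which $a$ does not lift to a closed
  loop.  This cover is a semipositive strong filling of a double cover
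  $\widetilde Y$ of $Y$.

  The sphere $S_2$ has two lifts, and each of them is the belt sphere of
  a surgery of index $2$ that produces $\widetilde Y$.  By
  Theorem~\ref{thm:GNW} again, the class dual to one of them extends to
  some $\kappa\in H^2(\widetilde X;\ZZ)$.  A lift $\widetilde\sigma$ of
  $\sigma$ is homologous to the difference of the two lifts of $b$, so
  $\kappa(\widetilde\sigma)=\pm1$.  Now choose a lift of the flap,
  together with the lifts of the two cocores whose ends are the lifted
  tongue and the sphere that the lifted flap touches.  These two disks
  are disjoint, which contradicts Proposition~\ref{prop:obstruction}
  applied to $\widetilde X$.
\end{proof}

\appendix

\section{Floer homology in a semipositive filling}\label{app}

Lagrangian Floer homology in a semipositive manifold can in general be
obstructed by disk bubbles.  We check here that this does not happen for
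admissible Lagrangians, so that the classical construction applies, with
sphere bubbles treated as in \cite{HS,McS}.

On $W$ and on a collar of $M$, fix a single tame almost complex
structure $J_0$ that is of contact type on the collar.  On the rest of
$X^+$, allow the almost complex structure to depend on the domain,
subject to the contact type conditions in Section~\ref{sec:strips}.
Lemma~\ref{lem:stokes}(a) has three consequences.  Applied near
infinity, it shows that all strips stay in a fixed compact set.  Applied
in the collar of $M$, it shows that nonconstant holomorphic spheres lie
in $W$, so they are all $J_0$-holomorphic.  It also shows that there are
no nonconstant holomorphic disks with boundary on an admissible
Lagrangian, because such a Lagrangian lies entirely above $M$.

Choose $J_0$ generically, so that all simple spheres are regular.  By
semipositivity, every holomorphic sphere then has $c_1\ge0$, and the
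nonconstant spheres with $c_1=0$ sweep out a set of codimension at least
four.  Every nonconstant strip passes through the region where the
almost complex structure is domain dependent, since its asymptotic
points lie there.  A generic perturbation in that region makes the
strips regular, and makes their evaluation maps transverse to those of
the simple spheres.  Strips that are already regular and stay away from
$W$, such as those of $CF_A$, require no perturbation.

Now consider a Gromov limit of strips of index at most two.  A sphere
cannot be attached to a constant strip, because the intersection points
lie outside $W$.  If the spheres had positive total Chern number, the
nonconstant strips in the limit would have total index at most zero,
which regularity excludes.  Spheres of Chern number zero cannot occur
either, since the strips of index at most two sweep out a set of
dimension at most three.  So the only degeneration is breaking.  By
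Gromov compactness there are finitely many rigid strips below each area
bound, and the weights are multiplicative under gluing.  Hence the
differential is defined over the Novikov field, and its square is zero.

Finally, a compactly supported isotopy of admissible Lagrangians is
generated by a Hamiltonian with compact support in $X^+$.  We choose the
collar of $M$ to be disjoint from this support, and we define
continuation maps and their homotopies with $J_0$ kept fixed.  They
involve moduli spaces of dimension at most one, and the same arguments
exclude bubbling in them.  This gives invariance under such isotopies
and independence of the almost complex structure on $X^+$.  Throughout
the paper we work with this one $J_0$.

\end{document}
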